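\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm}

\newcommand{\R}{{\mathbb R}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\EE}{{\mathcal E}}
\newcommand{\DD}{{\mathcal D}}
\newcommand{\VV}{{\mathcal V}}
\newcommand{\ve}{{\varepsilon}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Harmonic measure on Kleinian limit sets]{Singularity and dimension drop of harmonic measure on Kleinian limit sets in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Lambda\subset\R^{n+1}$, $n\geq2$, be the limit set of a Kleinian group, and assume that $\Lambda$ has positive capacity and is not a round $n$-sphere. We prove that harmonic measure is singular with respect to every conformal measure on the conical limit set. In particular, for geometrically finite groups it is singular with respect to the Patterson--Sullivan measure. For convex cocompact groups we prove that the dimension of harmonic measure is strictly smaller than the dimension of $\Lambda$. There is no restriction on the codimension or on the topology of $\Lambda$.
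\end{abstract}

\maketitle

\section{Introduction}

This paper compares two measures that live on the limit set $\Lambda\subset\R^{n+1}$ of a discrete group of M\"obius transformations. The first is the harmonic measure $\omega$ of $\R^{n+1}\setminus\Lambda$, that is, the distribution of the point where Brownian motion started at some $p\notin\Lambda$ first hits $\Lambda$. The second is the Patterson--Sullivan measure, which for a convex cocompact group is a multiple of the Hausdorff measure of $\Lambda$ in its own dimension.

One expects harmonic measure on a conformally self-similar fractal to be singular with respect to Hausdorff measure, and even to be carried by a subset of smaller dimension. The latter property is known as dimension drop. In the plane it has been studied since the work of Carleson \cite{Ca}. See Makarov and Volberg \cite{MV} and Volberg \cite{Vo} for Cantor repellers, Przytycki, Urba\'nski and Zdunik \cite{PUZ} for repellers that bound simply connected domains, and Zdunik \cite{Zd} for polynomial Julia sets. These works rely on complex analysis.

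Less is known in $\R^{n+1}$ for $n\geq2$. An $s$-AD-regular set has positive capacity exactly when $s>n-1$. For $s>n$, Tolsa \cite{To1} proved, under a capacity density condition, that $\omega$ and $\HH^s$ cannot be mutually absolutely continuous on a set of positive and finite measure. For $s=n$, mutual absolute continuity forces rectifiability \cite{AHM}. Azzam \cite{Az} proved the dimension drop for domains with uniformly non-flat $s$-AD-regular boundary when $s>n-\ve$, where $\ve$ depends on the regularity and non-flatness constants; see also Cai and Tolsa \cite{CT}. For AD-regular subsets of a hyperplane or of a $C^1$ hypersurface, Tolsa \cite{To2} obtained it when $n-\frac12\leq s<n$. Further results, such as those of Batakis \cite{Ba}, concern particular Cantor sets.

The theorems just quoted leave open the case of limit sets of dimension $s\in(n-1,n-\ve]$. One should not hope to treat this range by using AD-regularity alone: David, Jeznach and Julia \cite{DJJ} found AD-regular planar Cantor sets of small dimension on which $\omega$ is comparable to Hausdorff measure. We show that the group action rules out such behavior in every codimension, with the single obvious exception. The terms used in the statements are defined in Section \ref{secprel}.

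\begin{theorem}\label{teo1}
Let $n\geq2$ and let $\Gamma$ be a Kleinian group whose limit set $\Lambda\subset\R^{n+1}$ has positive Newtonian capacity and is not a round $n$-sphere. Let $\mu$ be a conformal measure for $\Gamma$ on $\Lambda$, of any dimension, and let $\Lambda_c$ be the conical limit set. Then $\omega$ and $\mu|_{\Lambda_c}$ are mutually singular.
\end{theorem}

No finiteness assumption is made on $\Gamma$, and the pole of $\omega$ may lie in any component of $\R^{n+1}\setminus\Lambda$. If $\Gamma$ is geometrically finite, the Patterson--Sullivan measure is carried by $\Lambda_c$ (see \cite{Ni}), and so it is singular with respect to $\omega$.

For convex cocompact groups we get more. We write $\dim\omega$ for the infimum of the Hausdorff dimensions of the Borel sets that carry $\omega$.

\begin{theorem}\label{teo2}
Let $n\geq2$ and let $\Gamma$ be a convex cocompact Kleinian group whose limit set $\Lambda\subset\R^{n+1}$ satisfies $\dim\Lambda>n-1$. Then either $\Lambda$ is a round $n$-sphere, or
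$$\dim\omega<\dim\Lambda.$$
\end{theorem}

If $\dim\Lambda\leq n-1$, such a limit set is polar and $\omega=0$. If $\Lambda$ is a round $n$-sphere, then $\omega$ is comparable to surface measure. So Theorem \ref{teo2} decides the question for all convex cocompact groups in dimension at least three. It covers Schottky groups as well as groups with connected limit set. The proof uses compactness and gives no explicit lower bound for the gap.

We use absolute continuity and the dynamics to produce a family of harmonic functions that vanish on the fractal. This idea goes back to the planar works \cite{MV} and \cite{Vo}. The new point is that the Riesz measures of these functions can be prescribed to any finite order at a given point. If $\Lambda$ lies in no sphere, this contradicts a bound for the dimension of spaces of harmonic functions, which we prove by the method of Colding and Minicozzi \cite{CM} and Li \cite{Li}. If $\Lambda$ lies in a sphere, it leads to an integral identity which forces $\Lambda$ to contain the circle through any three of its points.

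\section{Preliminaries}\label{secprel}

Throughout, $n\geq2$ and balls are open. The notation $A\lesssim B$ means $A\leq CB$, and $A\approx B$ means $A\lesssim B\lesssim A$. Constants may depend on $n$, $\Gamma$, $\mu$ and other fixed data, but never on the scale under consideration. We write $C(n)$ for constants depending only on $n$.

\subsection{Potentials and harmonic measure}

Let $\EE(x)=c_n|x|^{1-n}$, normalized by $-\Delta\EE=\delta_0$, and write $U\nu=\EE*\nu$. A property holds quasi-everywhere (q.e.) if it holds outside a polar set. Every non-polar Borel set contains the support of a compactly supported probability measure with continuous potential, and such a measure vanishes on polar sets.

Let $\Lambda\subset\R^{n+1}$ be compact and non-polar, and let $\omega$ be the harmonic measure of $\R^{n+1}\setminus\Lambda$ with pole $p$, considered as a measure on $\Lambda$. The Green function
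$$g=\EE(\cdot-p)-U\omega$$
is nonnegative, vanishes q.e.\ on $\Lambda$, and is subharmonic in $\R^{n+1}\setminus\{p\}$, where $\Delta g=\omega$. These facts can be found in \cite{AG}.

\subsection{Kleinian groups and conformal measures}

A Kleinian group $\Gamma$ is a discrete group of M\"obius transformations of $\R^{n+1}\cup\{\infty\}$. Its limit set $\Lambda$ is the set of accumulation points of an orbit in the hyperbolic space $\mathbb H^{n+2}$. A limit point is conical if an orbit accumulates at it within bounded distance of a geodesic ray, and $\Gamma$ is convex cocompact if all limit points are conical.

Our limit sets are always non-polar, so our groups are non-elementary. By a \emph{fixed point} we always mean a fixed point of a loxodromic element of $\Gamma$. We denote by $|\gamma'|$ the conformal factor of $\gamma$, and we say that $\gamma$ \emph{magnifies} $B(x,r)$ with constant $C_0$ if
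$$C_0^{-1}\leq r\,|\gamma'|\leq C_0\quad\mbox{ in }B(x,r).$$
In this case $\gamma(B(x,r))\supset B(\gamma x,1/C_0)$.

We need the following standard facts; see \cite{BM}, \cite{Su} and \cite{Ni}. In (K2) and (K3) it is assumed that $\infty\notin\Lambda$.
\begin{itemize}
\item[(K1)] Every orbit contained in $\Lambda$ is dense in $\Lambda$. The pairs formed by the attracting and the repelling fixed point of a loxodromic element are dense in $\Lambda\times\Lambda$.
\item[(K2)] If $x\in\Lambda_c$, there are radii $r_j\to0$ such that each $B(x,r_j)$ is magnified by an element of $\Gamma$, with a constant independent of $j$.
\item[(K3)] If $\Gamma$ is convex cocompact, every small enough ball centered in $\Lambda$ is magnified by an element of $\Gamma$, with a uniform constant. Moreover, if $s=\dim\Lambda$, then $\HH^s(\Lambda\cap B(x,r))\approx r^s$ for $x\in\Lambda$ and $0<r\leq1$.
\end{itemize}
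By (K1), the images under $\Gamma$ of a non-empty relatively open subset of $\Lambda$ cover $\Lambda$. Hence such a subset is non-polar. In particular, a property that holds q.e.\ on $\Lambda$ holds on a dense subset of $\Lambda$.

A \emph{conformal measure} of dimension $s$ is a nonzero Radon measure $\mu$ in $\R^{n+1}$, supported in $\Lambda$, such that
\begin{equation}\label{eqconf}
\mu(\gamma A)=\int_A|\gamma'|^s\,d\mu
\end{equation}
for all $\gamma\in\Gamma$ and all Borel sets $A\subset\R^{n+1}\setminus\{\gamma^{-1}\infty\}$. By (K1), its support is all of $\Lambda\cap\R^{n+1}$. In the situation of (K3), $\HH^s|_\Lambda$ is a conformal measure. If $\iota$ is any M\"obius map, the image of $|\iota'|^s\mu$ under $\iota$ is conformal for $\iota\Gamma\iota^{-1}$. We will make such changes of coordinates only for measures without atoms.

\subsection{The Kelvin transform}

Given $s$, we set
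\begin{equation}\label{eqexp}
a=s-\frac{n-1}2,\qquad \alpha=s-(n-1),\qquad f_\xi(y)=|y-\xi|^{-2a},\qquad f_\infty=1.
\end{equation}
If $\gamma$ is a M\"obius map, then $|\gamma'|^a$ is a positive multiple of $f_{\gamma^{-1}\infty}$. By the chain rule, for every $\xi$,
\begin{equation}\label{eqchain}
|\gamma'|^a\,(f_\xi\circ\gamma)=c\,f_{\gamma^{-1}\xi}\quad\mbox{ for some $c>0$.}
\end{equation}
The Kelvin transform $\gamma^*u=|\gamma'|^{(n-1)/2}\,u\circ\gamma$ preserves subharmonicity, and
\begin{equation}\label{eqkelvin}
\Delta(\gamma^*u)=|\gamma'|^{-(n-1)/2}\,(\gamma^{-1})_\#(\Delta u),
\end{equation}
where $\#$ denotes the image of a measure. In particular, if $\gamma\in\Gamma$ and $\Delta u=f\mu$, then \eqref{eqconf} gives
\begin{equation}\label{eqkelvin2}
\Delta(\gamma^*u)=|\gamma'|^a\,(f\circ\gamma)\,\mu.
\end{equation}

\section{The key proposition and the main idea}

\subsection{The key proposition}

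Let $\mu$ be a conformal measure of dimension $s$, let $B$ be a ball centered in $\Lambda$, and let $\xi\in(\R^{n+1}\cup\{\infty\})\setminus\overline B$. A \emph{$\xi$-potential in $B$} is a subharmonic function $u$ in $B$ such that
$$u\geq0,\qquad u=0\ \mbox{ q.e.\ on }\Lambda\cap B,\qquad \Delta u=f_\xi\,\mu.$$
Such a function is locally bounded. So if it exists, then $\mu$ has no atoms in $B$, and by (K1) it has none at all.

Suppose that $\gamma\in\Gamma$ and that $B'$ is a ball centered in $\Lambda$ with $\gamma(\overline{B'})\subset B$. By \eqref{eqchain} and \eqref{eqkelvin2}, a multiple of $\gamma^*u$ is a $\gamma^{-1}\xi$-potential in $B'$. For the same reason, the existence of a $\xi$-potential for some $\xi$ and some ball is not affected by M\"obius changes of coordinates.

\begin{proposition}[Key proposition]\label{propkey}
Let $\Gamma$ be a Kleinian group with non-polar limit set $\Lambda$, and let $\mu$ be a conformal measure. If there is a $\xi$-potential in some ball centered in $\Lambda$, then $\Lambda$ is a round $n$-sphere (or a hyperplane together with $\infty$).
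\end{proposition}

\subsection{Outline of the argument}

If either theorem fails, there are small balls in which $\omega$ is almost proportional to $\mu$. In Section \ref{secteo} we magnify these balls with elements of $\Gamma$ and show that the Kelvin transforms of the Green function converge to a $\xi$-potential. So the main task is Proposition \ref{propkey}.

The group moves $\xi$, so a single $\xi$-potential generates many others in a fixed ball. Their linear combinations $v$ vanish on $\Lambda$ and satisfy $\Delta v=f\mu$. In Section \ref{secpoles} we show that the Taylor polynomial of order $k$ of $f$, along the smallest sphere containing $\Lambda$, can be chosen freely.

If $\Lambda$ lies in no $n$-sphere, this yields a space of dimension about $k^{n+1}$ whose elements vanish to order at most $k+\alpha$ at a given point. But $|v|$ is subharmonic, and this allows only about $k^n$ dimensions.

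If $\Lambda$ lies in a hyperplane, both numbers are of order $k^n$ and there is no contradiction. In that case we use the polynomial densities to prove that
$$\int\big[K(y-x)-K(y)+x\cdot\nabla K(y)\big]\,d\mu(y)=0$$
for every smooth odd kernel $K$ homogeneous of degree $2-n$, when $0$, $\infty$ and $x$ are suitable fixed points. We then let $K$ tend to a primitive of $\EE$ in the direction of $x$. In the limit, the identity says that a nonnegative function, which is positive outside $\Lambda$, has integral zero on the segment $[0,x]$. So the segment lies in $\Lambda$.

\section{The similarity $S$, the plane $L$, and the set of poles $X$}\label{secpoles}

In this section and the next we work under the assumptions of Proposition \ref{propkey}.

\subsection{The similarity $S$ and the plane $L$}

Take any loxodromic element of $\Gamma$ and change coordinates so that it becomes
$$S=\lambda O,\qquad 0<\lambda<1,\quad O\mbox{ orthogonal}.$$
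We call such coordinates \emph{adapted}. Every fixed point is the origin of some adapted coordinates, and all that follows holds in any of them. We choose a sequence $I$ of integers $i\to\infty$ along which $O^i$ tends to the identity.

Let $E=\Lambda\setminus\{\infty\}$, let $L$ be the linear span of $E$, and let $m=\dim L$. Then $S(E)=E$, $S(L)=L$, and $\mu(SA)=\lambda^s\mu(A)$. Since $E$ is non-polar, $m=n$ or $m=n+1$. The set $L\cup\{\infty\}$ is the smallest generalized sphere that contains $\Lambda$, so it does not depend on the choice of coordinates.

\begin{lemma}\label{lemzar}
\begin{itemize}
\item[(a)] A polynomial on $L$ that vanishes on a non-empty relatively open subset of $E$ is zero.
\item[(b)] Let $x\in E$ be a fixed point and let $h$ be smooth in a neighborhood of $x$ in $L$. If $h(y)=o(|y-x|^k)$ as $y\to x$ in $E$, then all derivatives of $h$ of order at most $k$ vanish at $x$.
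\end{itemize}
\end{lemma}

\begin{proof}
Suppose that the first nonzero term in the Taylor expansion of $h$ at a fixed point $x$ has degree $j$, and that $h(y)=o(|y-x|^j)$ on $E$. These properties survive a change to adapted coordinates in which $x=0$. If $h_j$ is the term of degree $j$ in the new coordinates, then
\begin{equation}\label{eqlead}
h_j(y)=\lim_{i\in I}\lambda^{-ij}\,h(S^iy)=0\quad\mbox{ for all $y\in E$.}
\end{equation}
For $j=1$ this is impossible, because $E$ spans $L$.

Now let $P\neq0$ be a polynomial of least degree that vanishes on a non-empty relatively open set $G\subset E$. By minimality, $\nabla P$ does not vanish identically on $G$. By (K1), it is nonzero at some fixed point in $G$. This is the case $j=1$ just excluded, and so (a) holds. By (a), \eqref{eqlead} is impossible for every $j$, which gives (b).
\end{proof}

\subsection{The set of poles}

Let $B_0=B(0,2)$, and let $X$ be the set of points $\xi\in\R^{n+1}\setminus\overline{B_0}$ for which there is a $\xi$-potential in $B_0$.

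\begin{lemma}\label{lempoles}
The closure of $X$ contains $E\setminus\overline{B_0}$.
\end{lemma}

\begin{proof}
By assumption there is a $\xi_0$-potential in some ball $B$ centered in $\Lambda$. Given $\eta\in E\setminus\overline{B_0}$, use (K1) to find a loxodromic $\gamma\in\Gamma$ whose attracting fixed point is in $B$ and whose repelling fixed point $\eta'\notin\overline{B_0}$ is as close to $\eta$ as we wish. For large $j$ we have $\gamma^j(\overline{B_0})\subset B$, so there is a $\gamma^{-j}\xi_0$-potential in $B_0$. Since $\xi_0\notin B$, we have $\gamma^{-j}\xi_0\to\eta'$.
\end{proof}

The set $E\setminus\overline{B_0}$ is non-empty because $S^{-1}(E)=E$. Hence $X\neq\varnothing$.

\begin{lemma}\label{lemgrowth}
We have $\alpha>0$, and
\begin{equation}\label{eqgrowth}
\mu(B(x,r))\lesssim r^{n-1+\alpha},\qquad \sup_{\R^{n+1}}U\big(\mu|_{B(x,r)}\big)\lesssim r^\alpha
\end{equation}
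for $x=0$ and all $r>0$. If $x\in E$ is any other fixed point, \eqref{eqgrowth} holds for $r$ in any bounded range, with constants depending on $x$ and on the range.
\end{lemma}

\begin{proof}
Let $u$ be a $\xi$-potential in $B_0$. In $B(0,3/2)$ the function $u+U(f_\xi\mu|_{B(0,3/2)})$ is harmonic. As $u\geq0$, it follows that $U(\mu|_{B(0,1)})$ is bounded in $B(0,5/4)$, and therefore in $\R^{n+1}$. For all $i\in\mathbb Z$,
$$U\big(\mu|_{S^iA}\big)(S^iz)=\lambda^{i\alpha}\,U\big(\mu|_A\big)(z).$$
Take $z=0$ and $A=\{\lambda\leq|y|<1\}$, which has positive measure, and sum over $i\geq0$. The sum is finite, so $\alpha>0$. Taking $A=B(0,1)$ and using also $\mu(S^iA)=\lambda^{is}\mu(A)$, we get \eqref{eqgrowth} for $x=0$.

For another fixed point $x$, pass to adapted coordinates with origin at $x$. Near $x$ this change is bi-Lipschitz and multiplies $\mu$ by a function bounded above and below, which gives \eqref{eqgrowth} for small $r$. For the remaining radii it follows from the case $x=0$.
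\end{proof}

\subsection{Prescribing the density to finite order}

\begin{lemma}\label{lemjets}
For every $k\geq0$ and every polynomial $P$ on $L$ of degree at most $k$, there is a finite linear combination $f$ of the functions $f_\xi$, $\xi\in X$, such that
$$f(y)=P(y)+O(|y|^{k+1})\quad\mbox{ as $y\to0$ in $L$.}$$
\end{lemma}

\begin{proof}
Otherwise there is a nonzero polynomial $Q$ on $L$ of degree at most $k$ such that $Q(-\partial)f_\xi(0)=0$ for all $\xi\in X$, where the derivatives are taken along $L$. By Lemma \ref{lempoles} and continuity,
\begin{equation}\label{eqQ}
Q(\partial)\,|\xi|^{-2a}=0
\end{equation}
for $\xi\in E\setminus\overline{B_0}$. The left side is a polynomial times $|\xi|^{-2a-2k}$. So, by Lemma \ref{lemzar}(a), \eqref{eqQ} holds in all of $L\setminus\{0\}$.

Write $Q=\sum_{i,\ell}|\xi|^{2i}Y_{i,\ell}$, with $Y_{i,\ell}$ harmonic in $L$ and homogeneous of degree $\ell$. In $L$ we have
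\begin{align*}
\Delta|\xi|^{-2b}&=2b\,(2b+2-m)\,|\xi|^{-2b-2},\\
Y_{i,\ell}(\partial)|\xi|^{-2b}&=(-2)^\ell\, b(b+1)\cdots(b+\ell-1)\,Y_{i,\ell}(\xi)\,|\xi|^{-2b-2\ell}.
\end{align*}
Since $2a=n-1+2\alpha>n-1\geq m-2$, none of these coefficients vanishes for $b\geq a$. Thus \eqref{eqQ} reads
$$\sum_{i,\ell}c_{i,\ell}\,Y_{i,\ell}(\xi)\,|\xi|^{-2a-2i-2\ell}=0,\qquad c_{i,\ell}\neq0.$$
Terms with different $\ell$ are orthogonal on spheres, and terms with the same $\ell$ have different homogeneities. So every $Y_{i,\ell}$ is zero, a contradiction.
\end{proof}

\section{Proof of Proposition \ref{propkey}}

\subsection{The case $m=n+1$}

The next lemma is a version of the argument in \cite{CM} and \cite{Li}.

\begin{lemma}\label{lemcount}
Let $M\geq2$ and let $\VV$ be a finite dimensional subspace of $L^2(B(0,1))$. Suppose that, for all $z\in B(0,1)$ outside a fixed null set and all $v\in\VV$,
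\begin{equation}\label{eqmean}
v(z)^2\leq C(n)\,t^{-n-1}\int_{B(z,t)}v^2\,dx\quad\mbox{ for $0<t\leq1-|z|$.}
\end{equation}
Suppose also that, for some $c>0$,
\begin{equation}\label{eqlow}
\int_{B(0,r)}v^2\,dx\geq c\,r^{2M}\int_{B(0,1)}v^2\,dx\quad\mbox{ for all $v\in\VV$ and $0<r\leq1$.}
\end{equation}
Then $\dim\VV\leq C(n)\,M^n$.
\end{lemma}

\begin{proof}
Let $N=\dim\VV$ and $\theta=1-1/M$. Let $G(r)$ be the Gram determinant in $L^2(B(0,r))$ of a fixed basis of $\VV$ that is orthonormal in $L^2(B(0,1))$. By \eqref{eqlow}, $G(r)^{1/N}\geq c\,r^{2M}$.

Let $v_1,\ldots,v_N$ be a basis that is orthonormal in $L^2(B(0,r))$. Applying \eqref{eqmean} to $v=\sum_iv_i(z)v_i$, we get $\sum_iv_i(z)^2\leq C(n)(r-|z|)^{-n-1}$ for a.e.\ $z\in B(0,r)$. By the arithmetic-geometric mean inequality,
$$\left(\frac{G(\theta r)}{G(r)}\right)^{1/N}\leq\frac1N\int_{B(0,\theta r)}\sum_iv_i^2\,dx\leq\frac{C(n)M^n}N.$$
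Iterating, $c\,\theta^{2Mj}\leq(C(n)M^n/N)^j$ for all $j$. Hence $N\leq C(n)M^n\theta^{-2M}\leq16\,C(n)M^n$.
\end{proof}

Suppose that $m=n+1$ and fix $k\geq2$. By Lemma \ref{lemjets}, there are $N=\binom{k+n+1}{n+1}$ points $\xi_j\in X$ such that the Taylor polynomials of order $k$ at $0$ of the functions $f_{\xi_j}$ form a basis of the polynomials of degree at most $k$. Let $u_j$ be a $\xi_j$-potential in $B_0$. For $b\in\R^N$ put
$$v=\sum_jb_ju_j,\qquad f=\sum_jb_jf_{\xi_j},\qquad\mbox{so that}\quad\Delta v=f\mu.$$
We check the hypotheses of Lemma \ref{lemcount} for the space of these functions $v$.

The function $w=\sum_ju_j$ is nonnegative and upper semicontinuous, so it is continuous at its zeros. It vanishes on $\Lambda\cap B_0$ outside a polar set. Take a subharmonic function $\psi\leq0$ in $B_0$ which equals $-\infty$ on that polar set and is finite a.e. For $\ve>0$, the function $\max(|v|+\ve\psi,0)$ is subharmonic in $B_0\setminus\Lambda$. Since $|v|\leq|b|\,w$, it vanishes continuously at every point of $\Lambda\cap B_0$. So it is subharmonic in $B_0$. Letting $\ve\to0$, we obtain \eqref{eqmean} wherever $\psi(z)>-\infty$.

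To prove \eqref{eqlow}, let $F=f\circ S^i$ and $V=\lambda^{-i\alpha}\,v\circ S^i$, so that $\Delta V=F\mu$. Let $P$ be the Taylor polynomial of order $k$ of $F$ at $0$. For any fixed norm on the polynomials of degree at most $k$, the choice of the points $\xi_j$ gives
$$\|P\|\gtrsim\lambda^{ik}|b|,\qquad\sup_{B(0,1)}|F-P|\lesssim\lambda^{i(k+1)}|b|\lesssim\lambda^i\|P\|.$$
Fix $\chi\in C_c^\infty(B(0,1))$ with $\chi\geq0$ and $\chi(0)>0$. By Lemma \ref{lemzar}(a), $\int\chi P^2\,d\mu\approx\|P\|^2$. Hence, for large $i$,
$$\|P\|^2\lesssim\int\chi PF\,d\mu=\int V\,\Delta(\chi P)\,dx\lesssim\|V\|_{L^2(B(0,1))}\,\|P\|.$$
Undoing the scaling, we get
$$\int_{B(0,\lambda^i)}v^2\,dx\gtrsim\lambda^{2iM}|b|^2,\qquad M=k+\alpha+\frac{n+1}2.$$
So the functions $u_j$ are linearly independent and \eqref{eqlow} holds, with some $c$ depending on $k$. Lemma \ref{lemcount} now gives
$$\binom{k+n+1}{n+1}\leq C(n)\Big(k+\alpha+\frac{n+1}2\Big)^n,$$
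which is false for large $k$. Thus the case $m=n+1$ does not occur.

\subsection{The case $m=n$: expansions at the fixed points}

Now $L$ is a hyperplane, say $L=\{z_{n+1}=0\}$, and we have to show that $E=L$. For the rest of this section we assume that $E\neq L$. Then $\R^{n+1}\setminus E$ is connected. We call a function \emph{symmetric} if it is invariant under reflection in $L$. Averaging a $\xi$-potential in $B_0$ with its reflection, we may take all these potentials symmetric.

Let $x\in E$ be a fixed point, $B$ a ball centered at $x$, and $f$ a function with $|f(y)|\lesssim|y-x|^k$ on $E\cap B$. For a multi-index $\beta$ with $|\beta|\leq k$ we have $|\partial^\beta\EE(x-y)f(y)|\lesssim|y-x|^{1-n}$. So, by \eqref{eqgrowth}, we can define the symmetric harmonic polynomial
$$\Pi(z)=\sum_{|\beta|\leq k}\frac{(z-x)^\beta}{\beta!}\int_B\partial^\beta\EE(x-y)\,f(y)\,d\mu(y).$$
We claim that, for any $\tau\in(0,1)$ with $\tau\leq\alpha$,
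\begin{equation}\label{eqtaylor}
U(f\mu|_B)(z)=\Pi(z)+O(|z-x|^{k+\tau})\quad\mbox{ as $z\to x$.}
\end{equation}
Indeed, let $r=|z-x|$. By \eqref{eqgrowth}, the ball $B(x,2r)$ contributes $O(r^{k+\alpha})$ both to the potential and to $\Pi(z)$. By Taylor's formula, the rest of $B$ contributes to their difference at most a constant times
$$r^{k+1}\int_{B\setminus B(x,2r)}|y-x|^{-n}\,d\mu(y)\lesssim r^{k+\tau}.$$

\begin{lemma}\label{lemalpha}
We have $\alpha<1$.
\end{lemma}

\begin{proof}
Let $u$ be a symmetric $\xi$-potential in $B_0$, and suppose that $\alpha\geq1$. By \eqref{eqtaylor} with $k=0$, we have $u(z)=u(0)+O(|z|^\tau)$ for every $\tau<1$. The zeros of $u$ accumulate at $0$, so $u(0)=0$. Therefore the numbers
$$b_i=\lambda^{-i}\,u(\lambda^ie_{n+1})$$
grow more slowly than any exponential. They are positive: otherwise $u$ would vanish in $B_0\setminus L$, and then $\Delta u=0$.

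Choose a closed $n$-dimensional ball $D\subset L\setminus E$, so small that the sets $S^jD$ are pairwise disjoint. Join $D$ to $\pm e_{n+1}$ by a compact connected subset of $\R^{n+1}\setminus E$. Its images under $S^j$ lie in $B(0,1/2)\setminus E$ for $j\geq j_0$, say. By Harnack's inequality, $u\gtrsim\lambda^jb_j$ on $S^jD$ for $j\geq j_0$.

For $i>j\geq j_0$, the harmonic measure of $S^jD$ in the upper half of $B(0,1)$, with pole at $\lambda^ie_{n+1}$, is at least a constant times $\lambda^{i-j}$. Since $u$ is nonnegative and harmonic in this half-ball, we get
$$b_i\gtrsim\sum_{j_0\leq j<i}b_j.$$
So $b_i$ grows exponentially, a contradiction.
\end{proof}

Thus \eqref{eqtaylor} holds with $\tau=\alpha$.

\begin{lemma}\label{lemvanish}
Let $x$, $B$, $f$, $k$ be as above, and let $h$ be symmetric and harmonic in $B$. If $h-U(f\mu|_B)$ vanishes q.e.\ on $E\cap B$, then
$$\partial^\beta h(x)=\int_B\partial^\beta\EE(x-y)\,f(y)\,d\mu(y)\quad\mbox{ for all $|\beta|\leq k$.}$$
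\end{lemma}

\begin{proof}
By \eqref{eqtaylor}, $|(h-\Pi)(y)|\lesssim|y-x|^{k+\alpha}$ q.e.\ on $E$ near $x$. By continuity, this holds at all points of $E$ near $x$. By Lemma \ref{lemzar}(b), the derivatives of $h-\Pi$ along $L$ of order at most $k$ vanish at $x$. The other derivatives of order at most $k$ vanish as well, because $h-\Pi$ is symmetric and harmonic.
\end{proof}

\subsection{The case $m=n$: an identity for odd kernels}

Let $\EE_k(z,y)$ be $\EE(z-y)$ minus its Taylor polynomial of order $k$ in the variable $z$ at $z=0$. For a polynomial $P$ on $L$, homogeneous of degree $k$, we define
$$u_P(z)=-\int\EE_k(z,y)\,P(y)\,d\mu(y).$$
The integrand is $O(|y|^{1-n})$ near $0$ and $O(|y|^{-n})$ near $\infty$. As $0<\alpha<1$, \eqref{eqgrowth} shows that the integral converges absolutely for every $z$. In particular, for $P=1$,
\begin{equation}\label{equ1}
u_1(z)=\int\big[\EE(y)-\EE(z-y)\big]\,d\mu(y).
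\end{equation}

\begin{lemma}\label{lemuP}
Each function $u_P$ vanishes q.e.\ on $E$. Moreover, $u_1\geq0$ in $\R^{n+1}$ and $u_1>0$ outside $E$.
\end{lemma}

\begin{proof}
Take $f$ as in Lemma \ref{lemjets}, and let $v$ be the corresponding linear combination of symmetric $\xi$-potentials. In $B=B(0,1)$ we have $v=h-U(f\mu|_B)$, with $h$ symmetric and harmonic. By Lemma \ref{lemvanish} with $x=0$,
$$v(z)=-\int_B\EE_k(z,y)\,f(y)\,d\mu(y)+O(|z|^{k+1}).$$
Therefore, for each fixed $z$,
$$\lambda^{-i(k+\alpha)}\,v(S^iz)=-\int_{B(0,\lambda^{-i})}\EE_k(z,y)\,\lambda^{-ik}f(S^iy)\,d\mu(y)+O\big(\lambda^{i(1-\alpha)}\big).$$
By dominated convergence, this tends to $u_P(z)$ along $I$. A countable union of polar sets is polar, so $u_P=0$ q.e.\ on $E$.

For $P=1$ we may take $f=f_\xi/f_\xi(0)$. Then $v\geq0$, and so $u_1\geq0$. The function $u_1$ is harmonic in the connected set $\R^{n+1}\setminus E$. It is not identically zero there, since $E$ has zero volume and $\Delta u_1=\mu$. So it is positive there.
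\end{proof}

\begin{lemma}\label{lemodd}
Let $x\in E\setminus\{0\}$ be a fixed point, and let $K\in C^\infty(L\setminus\{0\})$ be odd and homogeneous of degree $2-n$. Then
\begin{equation}\label{eqodd}
\int\big[K(y-x)-K(y)+x\cdot\nabla K(y)\big]\,d\mu(y)=0.
\end{equation}
\end{lemma}

\begin{proof}
The integrand is $O(|y|^{1-n})$ near $0$, $O(|y-x|^{2-n})$ near $x$, and $O(|y|^{-n})$ near $\infty$. So the integral converges, and it is continuous with respect to the $C^2$ norm of $K$ on the unit sphere of $L$. By approximation, it suffices to consider
$$K(y)=P(y)\,|y|^{2-n-k},$$
where $P$ is a homogeneous polynomial on $L$ of odd degree $k$. Since $k-1$ is even, for $y\in L\setminus\{0\}$ we have
\begin{equation}\label{eqnormal}
P(y)\,\partial_{n+1}^{k-1}\EE(-y)=c\,K(y),\qquad c\neq0.
\end{equation}

Write $P(y-x)=\sum_{j=0}^kP_j(y)$, where $P_j$ is homogeneous of degree $j$ in $y$ and of degree $k-j$ in $x$. By Lemma \ref{lemuP}, $v=\sum_ju_{P_j}$ vanishes q.e.\ on $E$. By the definition of $u_{P_j}$,
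$$v(z)=-\int\big[\EE(z-y)\,P(y-x)-T(z,x,y)\big]\,d\mu(y),$$
where $T$ is the Taylor polynomial of order $k$ of $\EE(z-y)P(y-x)$ in the pair of variables $(z,x)$ at $(0,0)$. In $B=B(x,|x|/2)$ we have $v=h-U(P(\cdot-x)\mu|_B)$, with
$$h(z)=\int_BT(z,x,y)\,d\mu(y)-\int_{B^c}\big[\EE(z-y)P(y-x)-T(z,x,y)\big]\,d\mu(y).$$
This function is symmetric and harmonic in $B$, and it can be differentiated under the integral signs. Lemma \ref{lemvanish}, applied at $x$ with $\partial^\beta=\partial_{n+1}^{k-1}$, gives
$$\int\partial_{z_{n+1}}^{k-1}\big[\EE(z-y)P(y-x)-T(z,x,y)\big]\Big|_{z=x}\,d\mu(y)=0.$$
By \eqref{eqnormal}, the first term of the integrand equals $c\,K(y-x)$. Also, $\partial_{z_{n+1}}^{k-1}T$ is the first order Taylor polynomial in $(z,x)$ of $\partial_{n+1}^{k-1}\EE(z-y)P(y-x)$. For $z=x$ it is therefore the first order Taylor polynomial of $x\mapsto c\,K(y-x)$, namely $c\,(K(y)-x\cdot\nabla K(y))$. This proves \eqref{eqodd}.
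\end{proof}

\subsection{The case $m=n$: segments in the limit set}

\begin{lemma}\label{lemseg}
For every $x\in E$, the segment $[0,x]$ is contained in $E$.
\end{lemma}

\begin{proof}
Since $E$ is closed, by (K1) we may assume that $x\neq0$ is a fixed point. After a rotation, $x=\ell e_1$ with $\ell>0$. We write the points of $L$ as $y=(y_1,y')$. For $0<\ve\leq1$, let
$$\kappa(t,\rho)=\int_0^t(\sigma^2+\rho^2)^{\frac{1-n}2}\,d\sigma,\qquad
\rho_\ve(y)=\big(|y'|^2+\ve^2y_1^2\big)^{1/2},\qquad K_\ve(y)=\kappa(y_1,\rho_\ve(y)).$$
The kernel $K_\ve$ is smooth in $L\setminus\{0\}$, odd, and homogeneous of degree $2-n$. By Lemma \ref{lemodd}, the function
$$F_\ve(y)=K_\ve(y-x)-K_\ve(y)+\ell\,\partial_1K_\ve(y)$$
satisfies $\int F_\ve\,d\mu=0$. If $y'\neq0$, then
\begin{equation}\label{eqlimF}
\lim_{\ve\to0}F_\ve(y)=\int_0^\ell\big(|y|^{1-n}-|y-te_1|^{1-n}\big)\,dt.
\end{equation}

To pass to the limit under the integral, we dominate $F_\ve$ by means of
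$$J(y)=\int_{-|y|}^{|y|}|y-te_1|^{1-n}\,dt.$$
By Fubini's theorem and \eqref{eqgrowth},
\begin{equation}\label{eqJ}
\int_{B(0,r)}J\,d\mu\lesssim r^{1+\alpha}\quad\mbox{for all $r>0$},\qquad\int_{B(x,3\ell)}J(y-x)\,d\mu(y)<\infty.
\end{equation}
As $J=\infty$ on the axis $\{y'=0\}$ minus the origin, this axis has $\mu$-measure zero. Integrating only between $0$ and $y_1$, we see that $|K_\ve|\leq J$. Integrating only over $|t-y_1|\leq|y'|$, we see that $|y'|^{2-n}\lesssim J(y)$.

Since $\rho_\ve\geq\ve|y|$, we have $|\partial_1^j\rho_\ve|\leq\rho_\ve\,|y|^{-j}$ for $j=1,2$. At the point $(t,\rho)=(y_1,\rho_\ve(y))$,
$$|\kappa_t|\leq|y|^{1-n},\qquad|\kappa_{tt}|+|\kappa_{t\rho}|\lesssim|y|^{-n},\qquad|\kappa_\rho|\lesssim\rho_\ve^{1-n},\qquad|\kappa_{\rho\rho}|\lesssim\rho_\ve^{-n}.$$
By the chain rule, and because $n\geq2$ and $\rho_\ve\geq|y'|$,
$$|\partial_1^jK_\ve(y)|\lesssim|y|^{-j}\,|y'|^{2-n}\quad\mbox{ for $j=1,2$,}$$
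uniformly in $\ve$. Using Taylor's formula in the first variable when $|y|\geq2\ell$, we obtain
$$|F_\ve(y)|\lesssim
\begin{cases}
J(y-x)+|y|^{-1}J(y)&\mbox{ if $|y|<2\ell$,}\\
|y|^{-2}J(y)&\mbox{ if $|y|\geq2\ell$.}
\end{cases}$$
The right side is $\mu$-integrable, by \eqref{eqJ} and the fact that $0<\alpha<1$.

By dominated convergence, the right side of \eqref{eqlimF} has integral zero with respect to $\mu$. The integrals \eqref{equ1} converge absolutely, with a uniform bound for $z\in[0,x]$. So Fubini's theorem gives
$$\int_0^\ell u_1(te_1)\,dt=0.$$
By Lemma \ref{lemuP}, almost every point of $[0,x]$ belongs to $E$. As $E$ is closed, the whole segment does.
\end{proof}

We can now finish the proof of Proposition \ref{propkey}. For distinct points $p,q,x$, let $A(p,q,x)$ be the closed arc of the circle through them that joins $p$ to $x$ and avoids $q$. Lemma \ref{lemseg} holds in all adapted coordinates. So $A(p,q,x)\subset\Lambda$ whenever $x\in\Lambda$ and $p,q$ are the two fixed points of a loxodromic element. By (K1), the same is true for all distinct $p,q,x\in\Lambda$.

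Taking $q=\infty$, and then $p=\infty$, we find that $E$ contains the straight line through any two of its points. Since $0\in E$, the set $E$ is a linear subspace, and so $E=L$. This contradicts our assumption, and the proposition follows. \qed

\section{Proof of Theorems \ref{teo1} and \ref{teo2}}\label{secteo}

We return to the original coordinates, in which $\Lambda$ is a compact subset of $\R^{n+1}$.

\subsection{Magnifying the Green function}

\begin{lemma}\label{lemblow}
Let $\mu$ be a conformal measure of dimension $s$ on the non-polar limit set $\Lambda$. Let $B_j=B(x_j,r_j)$, with $x_j\in\Lambda$ and $r_j\to0$, be balls magnified by elements of $\Gamma$ with a uniform constant. Suppose that there are numbers $t_j>0$ such that
\begin{equation}\label{eqclose}
\sup_\varphi\left|\int\varphi\,d(t_j\omega-\mu)\right|=o(r_j^s),
\end{equation}
where the supremum is over the $r_j^{-1}$-Lipschitz functions $\varphi$ that vanish outside $B_j$. Then $\Lambda$ is a round $n$-sphere.
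\end{lemma}

\begin{proof}
Let $\gamma_j^{-1}\in\Gamma$ magnify $B_j$. Passing to a subsequence, we may assume that $\gamma_j^{-1}x_j$ converges. Then there is a ball $B$ centered in $\Lambda$ such that, for large $j$, $\gamma_j(3B)\subset B_j$ and $\phi_j:=|\gamma_j'|/r_j\approx1$ in $3B$. Each $\phi_j^a$ is a multiple of $f_{\xi_j}$, with $\xi_j=\gamma_j^{-1}\infty\notin3B$. So, along a further subsequence, $\phi_j$ converges locally uniformly in $3B$ to a function $\phi\approx1$ with $\phi^a=cf_\xi$, for some $c>0$ and $\xi\notin3B$.

For large $j$ the pole of $g$ is outside $B_j$. Then
$$u_j=t_j\,r_j^{-a}\,\gamma_j^*g$$
is nonnegative and subharmonic in $3B$, and it vanishes q.e.\ on $\Lambda\cap3B$. By \eqref{eqkelvin} and \eqref{eqconf},
$$\Delta u_j=\phi_j^{-(n-1)/2}\,r_j^{-s}\,(\gamma_j^{-1})_\#(t_j\omega),\qquad r_j^{-s}\,(\gamma_j^{-1})_\#\mu=\phi_j^s\,\mu.$$
Thus \eqref{eqclose} shows that $\Delta u_j\to cf_\xi\mu$ weakly in $3B$.

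Take $\chi\in C_c(3B)$ with $\chi\geq0$ and $\chi=1$ in $2B$. The functions $h_j=u_j+U(\chi\,\Delta u_j)$ are nonnegative and harmonic in $2B$. Let $\sigma$ be any probability measure with compact support in $\Lambda\cap B$ and continuous potential. Such measures exist because $\Lambda\cap B$ is non-polar. Since $\int u_j\,d\sigma=0$,
\begin{equation}\label{eqsigma}
\int h_j\,d\sigma=\int\chi\,U\sigma\,d(\Delta u_j)\longrightarrow\int U(c\chi f_\xi\mu)\,d\sigma.
\end{equation}
By Harnack's inequality, a subsequence of $h_j$ converges locally uniformly in $2B$ to a harmonic function $h$.

The subharmonic function $u=h-U(c\chi f_\xi\mu)$ is the limit of $u_j$ in the sense of distributions. So $u\geq0$ a.e., and hence everywhere in $2B$. By \eqref{eqsigma}, $\int u\,d\sigma=0$ for every $\sigma$ as above, which means that $u=0$ q.e.\ on $\Lambda\cap B$. Thus $u/c$ is a $\xi$-potential in $B$, and Proposition \ref{propkey} applies.
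\end{proof}

\subsection{Proof of Theorem \ref{teo1}}

Suppose that $\omega$ and $\mu|_{\Lambda_c}$ are not mutually singular. By the Lebesgue--Besicovitch differentiation theorem, there are $x\in\Lambda_c$ and $t\in(0,\infty)$ such that
$$|t\omega-\mu|(B(x,r))=o\big(\mu(B(x,r))\big)\quad\mbox{ as $r\to0$.}$$
Let $r_j$ be the radii given by (K2). Applying \eqref{eqconf} to the magnifying elements, we get $r_j^{-s}\mu(B(x,r_j))\lesssim\mu(\Lambda)$. So \eqref{eqclose} holds with $x_j=x$ and $t_j=t$. By Lemma \ref{lemblow}, $\Lambda$ is a round $n$-sphere, contrary to the hypothesis. \qed

\subsection{Proof of Theorem \ref{teo2}}

Let $s=\dim\Lambda$ and $\mu=\HH^s|_\Lambda$. Since $s>n-1$, the set $\Lambda$ is non-polar. We assume that $\dim\omega=s$ and verify the hypothesis of Lemma \ref{lemblow}. The square root sums used below come from Bourgain \cite{Bo}; see also \cite{Ba} and \cite{Az}.

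We use a system of dyadic cubes on $\Lambda$ (see \cite{HK}). For some $\delta\in(0,1)$ there are nested Borel partitions $\DD_i$ of $\Lambda$, $i\geq0$, such that each $Q\in\DD_i$ has a point $z_Q\in\Lambda$ with
$$\Lambda\cap B(z_Q,c\delta^i)\subset Q\subset B(z_Q,C\delta^i).$$
By (K3), $\mu(Q)\approx\delta^{is}$. For $Q\in\DD_i$, let $\DD_N(Q)$ be the family of cubes of $\DD_{i+N}$ contained in $Q$.

We claim that for every $N\geq1$ there is a cube $Q\in\DD_i$, with $i\geq N$ and $\omega(Q)>0$, such that
\begin{equation}\label{eqcube}
\sum_{R\in\DD_N(Q)}\left|\frac{\omega(R)}{\omega(Q)}-\frac{\mu(R)}{\mu(Q)}\right|\leq\frac1N.
\end{equation}
Suppose that this fails for some $N$. For probability vectors $(p_R)$ and $(q_R)$, the Cauchy--Schwarz inequality gives $\sum\sqrt{p_Rq_R}\leq1-\frac18(\sum|p_R-q_R|)^2$. So, with $\theta=1-1/(8N^2)$, every $Q\in\DD_i$ with $i\geq N$ satisfies
$$\sum_{R\in\DD_N(Q)}\sqrt{\omega(R)\mu(R)}\leq\theta\,\sqrt{\omega(Q)\mu(Q)}.$$
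By iteration, $\sum_{Q\in\DD_{jN}}\sqrt{\omega(Q)\mu(Q)}\lesssim\theta^j$.

Call $Q\in\DD_{jN}$ heavy if $\omega(Q)>\theta^{-j}\mu(Q)$. The cubes of $\DD_{jN}$ that are not heavy have total harmonic measure $O(\theta^{j/2})$. By the Borel--Cantelli lemma, $\omega$-a.e.\ point belongs to a heavy cube of $\DD_{jN}$ for all large $j$. The heavy cubes of $\DD_{jN}$ have total $\mu$-measure at most $\theta^j$, so there are $O(\theta^j\delta^{-jNs})$ of them. Choose $t<s$ with $\theta\,\delta^{N(t-s)}<1$. Then $\omega$ is carried by a set of $\HH^t$-measure zero. This contradicts $\dim\omega=s$ and proves the claim.

For each $N$, take $Q\in\DD_i$ as in \eqref{eqcube}, and put
$$r_N=c\delta^i,\qquad B_N=B(z_Q,r_N),\qquad t_N=\frac{\mu(Q)}{\omega(Q)}.$$
Then $r_N\to0$. An $r_N^{-1}$-Lipschitz function $\varphi$ that vanishes outside $B_N$ is bounded by $1$, vanishes on $\Lambda\setminus Q$, and oscillates by $O(\delta^N)$ on each cube of $\DD_N(Q)$. So \eqref{eqcube} gives
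$$\left|\int\varphi\,d(t_N\omega-\mu)\right|\lesssim\Big(\frac1N+\delta^N\Big)\,\mu(Q)=o(r_N^s).$$
By (K3), the balls $B_N$ are magnified with a uniform constant for large $N$. Lemma \ref{lemblow} shows that $\Lambda$ is a round $n$-sphere. \qed

\end{document}
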